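\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\Alt}{{\mathrm{Alt}}}
\newcommand{\Sym}{{\mathrm{Sym}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{con}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{rk}[theorem]{Remark}

\begin{document}

\title{On three conjectures about conjugacy growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guba and Sapir conjectured that exponential growth implies exponential conjugacy growth for amenable groups, for diagram groups and for groups acting on trees. We settle all three conjectures. Every finitely generated non-Abelian subgroup of a diagram group has exponential conjugacy growth, with a universal lower bound on the rate. The other two conjectures are false: an elementary amenable group, or a simple amalgamated product, can have exponential growth and linear conjugacy growth. For minimal actions on trees we show that counterexamples are of only two kinds.
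\end{abstract}

\maketitle

\section{Introduction}

On a closed negatively curved manifold, closed geodesics correspond to non-trivial conjugacy classes of the fundamental group, and Margulis \cite{Mar} found the exact exponential asymptotics of their number. The same counting problem makes sense in any finitely generated group.

\begin{df}
The \emph{conjugacy growth function} $g_c(n)$ of a group $G$ with a finite generating set $X$ is the number of conjugacy classes that contain an element of length at most $n$. It is \emph{exponential} if $\liminf g_c(n)^{1/n}>1$.
\end{df}

Exponential growth alone says nothing about $g_c$. Osin \cite{Osin} found groups of exponential growth with two conjugacy classes, and Hull and Osin \cite{HO} realized, up to equivalence, every non-decreasing and at most exponential function as a conjugacy growth function. Guba and Sapir \cite{GS} conjectured that such behavior is impossible for amenable groups, diagram groups and groups acting on trees. They proved that $g_c$ is exponential for diagram groups containing $\Z\wr\Z$, and for HNN extensions of a group $H$ whose associated subgroups satisfy $AB\cup BA\ne H$. Exponential conjugacy growth has since been established for solvable \cite{BC} and linear \cite{BCLM} groups that are not virtually nilpotent, for acylindrically hyperbolic groups \cite{HO}, and for the R.~Thompson groups $T$ and $V$ \cite{EEL}.

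We strengthen both theorems of \cite{GS} and decide its three conjectures. The conjecture on diagram groups is true, even for subgroups and with a rate independent of the group and of the generating set (Theorem \ref{diag}). For HNN extensions it is enough that $A$ and $B$ be proper, and this condition cannot be dropped. More generally, a group acting minimally on a tree has exponential conjugacy growth unless it fixes an end or is highly transitive on geodesics (Theorem \ref{tree}). Both exceptions contain groups of exponential growth and linear conjugacy growth (Theorems \ref{amen} and \ref{amal}). These groups disprove the other two conjectures.

Our examples are given by infinite presentations. We do not answer the question, also raised in \cite{GS}, whether a finitely presented group of exponential growth can have subexponential conjugacy growth.

\section{Amenable groups}

\begin{con}[{\cite[Conjecture 2.1]{GS}}]\label{c1}
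Let $G$ be finitely generated and amenable. If $G$ has exponential growth, then $g_c$ is exponential. If $g_c$ is polynomial, then $G$ is virtually nilpotent.
\end{con}

Breuillard and de Cornulier proved this for virtually solvable groups and asked about elementary amenable groups \cite[Problem 1.3]{BC}. Both parts fail in that class.

\begin{theorem}\label{amen}
Let $f\colon\N\to\N$ tend to infinity. There is a group $G=L\rtimes\la t\ra$, with $L$ locally finite and $\la t\ra\cong\Z$, generated by $t$ and an element $x\in L$, such that:
\begin{enumerate}
\item $t$ and $xt$ freely generate a free subsemigroup;
\item two elements are conjugate if and only if they have the same order and the same image in $G/L$;
\item $2n+1\le g_c(n)\le 2n+f(n)$ for all large $n$.
\end{enumerate}
\end{theorem}

\begin{rk}
Linear growth is the slowest possible here. Induction on Chou's hierarchy \cite{Chou} shows that an infinite finitely generated elementary amenable group has a finite index subgroup mapping onto $\Z$.
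\end{rk}

Like the amenable groups in \cite{OOS}, our group is a (locally finite)-by-cyclic group obtained as a limit. As in P.~Hall's universal group \cite{Hall59}, elements of equal order are made conjugate by letting them act freely on a finite set.

\subsection{Groups defined by two words}

Let $\Phi$ be the free group on $x,t$, let $\chi\colon\Phi\to\Z$ be the exponent sum of $t$, and put $x_i=t^ixt^{-i}$. The $x_i$ freely generate $\Phi_0=\ker\chi$.

A \emph{scheme} over a finite non-Abelian simple group $Q$ is a pair $S=(U,V)$ of distinct words of equal length in the alphabet $Q$ such that the letters of $U$ generate $Q$. Let $\Omega(S)$ be the set of sequences $\xi\colon\Z\to Q$ that can be cut into copies of $U$ and $V$. It is invariant under the shift $(\sigma\xi)(j)=\xi(j+1)$. A function $\Omega(S)\to Q$ is \emph{local} if it depends on finitely many coordinates. Under pointwise multiplication, local functions form a locally finite group $C(S)$ of exponent dividing $|Q|$.

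Form $C(S)\rtimes\la t\ra$, where $t$ has infinite order and $tut\iv=u\circ\sigma$. Let $G(S)$ be the subgroup generated by $t$ and the function $x(\xi)=\xi(0)$. Then $x_i(\xi)=\xi(i)$, and every $w\in\Phi_0$ defines a local function $w(\xi)$. All relations of $G(S)$ lie in $\Phi_0$, and $x\ne1$ in $G(S)$. We call $S$ \emph{full} if $G(S)$ contains $C(S)$.

A \emph{refinement} of $S$ is a scheme $S'$ over $Q$ whose two words are concatenations of copies of $U$ and $V$. Restriction to $\Omega(S')\subseteq\Omega(S)$ gives homomorphisms $C(S)\to C(S')$ and $G(S)\to G(S')$.

\begin{lemma}\label{refine}
For every finite set $E\subset\Phi\setminus\Phi_0$, every scheme has a full refinement $S'$ such that each $g\in E$ is conjugate to $t^{\chi(g)}$ in $G(S')$.
\end{lemma}

\proof
Refinements can be iterated, so it is enough to treat one element $g$. Inverting it if necessary, write $g=wt^n$, where $n>0$ and $w$ is a word in $x_{-r},\dots,x_r$. Choose $b\ge a\ge\max(r,2)$ with $n\mid a+b+1$. Put $\ell=|U|$, $e=|Q|$ and
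$$B_0=U^aUU^b,\quad B_1=U^aVU^b,\quad U'=B_0^eB_1^{2e},\quad V'=B_0^{2e}B_1^e .$$
Let $S'=(U',V')$. Take $\xi\in\Omega(S')$, cut into copies of $U'$ and $V'$, which we call blocks.

Call $j$ a \emph{defect} if $\xi(j)\ne\xi(j-\ell)$. Defects occur only in a copy of $V$ or in the copy of $U$ following it. The first defect in a copy of $V$ is at the first place where $V$ differs from $U$. Copies of $V$ are separated by at least four copies of $U$. So these first defects are exactly the defects $j$ with no defect in $[j-2\ell,j)$, and the defects locate the copies of $V$. A copy of $V$ is the last one in its block exactly when no copy of $V$ starts $|B_1|$ positions later. Hence, for some constant $K$, the defects in $[j-K,j+K]$ determine the type and the position of the block covering $j$. In particular, they determine $\xi(j)$.

To prove fullness, consider the restrictions of sequences from $\Omega(S')$ to $[-M,M]$, for large $M$. Each restriction defines an epimorphism from $\la x_{-M},\dots,x_M\ra$ onto $Q$. If two restrictions differ by an automorphism $\alpha$ of $Q$, they have the same defects. They then agree on a segment containing a copy of $U$, so $\alpha=1$. By a lemma of P.~Hall \cite{Hall36}, if no two of $m$ epimorphisms onto $Q$ differ by an automorphism of $Q$, then together they give an epimorphism onto $Q^m$. So every function of the coordinates in $[-M,M]$ lies in $G(S')$.

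Now let $s\le0$ be the first position of the block of $\xi$ covering $0$. Define a local function
$$u(\xi)=\prod_{s\le j<0,\ n\mid j}w(\sigma^j\xi),$$
with factors in increasing order of $j$. We claim that $u(\sigma^n\xi)=u(\xi)w(\xi)$. This is clear if $0$ and $n$ lie in the same block. Otherwise $u(\sigma^n\xi)=1$, and $u(\xi)w(\xi)$ is the product of the $w(\sigma^j\xi)$ over all multiples $j$ of $n$ in a block. Both $B_0$ and $B_1$ begin and end with $U^a$ and have length divisible by $n$. So all copies of $B_i$ in this block contribute the same factor $q_i\in Q$. The product is $q_0^eq_1^{2e}$ or $q_0^{2e}q_1^e$, hence trivial. This proves the claim, and so $ugu\iv=uw(u\circ\sigma^n)\iv t^n=t^n$.
\endproof

\subsection{Changing the finite group}

\begin{lemma}\label{alt}
Let $P$ be a non-trivial finite perfect group with trivial center, $D=P\times P$, and $\Delta\le D$ the diagonal. Let $D$ act freely on a sufficiently large finite set $Y$, and let $Z$ be the centralizer of $\Delta$ in $\Sym(Y)$. Then the subgroups $zDz\iv$, $z\in Z$, generate $\Alt(Y)$.
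\end{lemma}

\proof
The group $Z$ is transitive on $Y$ and on ordered pairs of points from different $\Delta$-orbits. Consider a $\la D,Z\ra$-invariant equivalence relation with more than one class. Each class lies in a $\Delta$-orbit. So the class of $y$ is $Ky$ for a subset $K\subseteq\Delta$, which by $Z$-invariance does not depend on $y$. Since $D$ acts freely and preserves the relation, $dK=Kd$ for all $d\in D$. Thus $(k,k)\in K$ implies $(k,pkp\iv)\in\Delta$ for all $p\in P$, so $k=1$. Hence $\la D,Z\ra$ is primitive.

By Jordan's theorem \cite[Section 3.3]{DM}, a primitive group with a non-trivial element moving at most $m$ points contains the alternating group once its degree is large in terms of $m$. The group $Z$ has a non-trivial element supported on one $\Delta$-orbit, so $\la D,Z\ra\ge\Alt(Y)$. The subgroups $zDz\iv$ generate a non-trivial normal subgroup of $\la D,Z\ra$. It lies in $\Alt(Y)$ because $D$ is perfect, so it equals $\Alt(Y)$.
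\endproof

It is essential that $Q'$ in the next lemma does not depend on $R$.

\begin{lemma}\label{change}
Let $S$ be a full scheme and $E\subset\Phi_0$ a finite set. There is a finite non-Abelian simple group $Q'$ with the following property. For every finite set $R$ of relations of $G(S)$ there is a scheme $S'$ over $Q'$ such that $R$ holds in $G(S')$, and any two words of $E$ having the same order in $G(S)$ are conjugate in $C(S')$.
\end{lemma}

\proof
Every finite piece of a sequence from $\Omega(S)$ extends to a periodic sequence from $\Omega(S)$. So for some $N$, every $g\in E$ takes all its values on the finite, non-empty, shift-invariant set $\Pi$ of $N$-periodic sequences in $\Omega(S)$. Apply Lemma \ref{alt} to $P=Q^\Pi$, keep its notation, and put $Q'=\Alt(Y)$.

For each $\xi\in\Pi$, obtain $\xi'\in\Omega(S)$ by cutting $\xi$ into copies of $U$ and $V$ and replacing one of them by the other word. Define $\delta\colon\Z\to D$ by
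$$\delta(j)=\big((\xi(j))_{\xi\in\Pi},\ (\xi'(j))_{\xi\in\Pi}\big).$$
Outside a finite interval, $\delta$ agrees with an $N$-periodic sequence $\delta_0\colon\Z\to\Delta$. For $w\in\Phi_0$, the coordinates of $w(\sigma^j\delta)$ are the elements $w(\sigma^j\xi)$ and $w(\sigma^j\xi')$. So $w(\sigma^j\delta)=1$ for $w\in R$, and for $g\in E$ the order of $g(\sigma^j\delta)$ equals the order of $g$ in $G(S)$. The $2|\Pi|$ sequences $\xi,\xi'$ are distinct, so a local function can take arbitrary values on them. Since $S$ is full, the letters $\delta(j)$ generate $D$.

Choose $r$ so that all words of $E\cup R$ involve only $x_{-r},\dots,x_r$. Let $W$ be the word $\delta(-M)\dots\delta(M-1)$. Here $M$ is a multiple of $N$ so large that the letters of $W$ generate $D$, and $\delta(j)=\delta_0(j)$ for $|j|\ge M-2r-1$. For $z\in Z$, let $W_z$ be obtained by conjugating every letter of $W$ by $z$. Let $T$ be the concatenation of all the $W_z$. Its letters generate $Q'$. Since $D\ne Q'$, we have $W_{z_0}\ne W$ for some $z_0$. Put $S'=(TW,TW_{z_0})$.

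The first and the last $2r$ letters of $W$ lie in $\Delta$, so they are the same in all $W_z$. Hence a subword of length $2r+1$ of a sequence $\eta\in\Omega(S')$ either lies inside some $W_z$ or is a subword of $\delta_0$. In both cases it is a $Z$-conjugate of a subword of $\delta$. So for $w\in E\cup R$ the element $w(\eta)$ is a $Z$-conjugate of some $w(\sigma^j\delta)$. In particular, $R$ holds in $G(S')$.

Let $g,h\in E$ have order $d$ in $G(S)$. Since $D$ acts freely, each of the permutations $g(\eta),h(\eta)$ consists of $|Y|/d\ge2$ cycles of length $d$. Such a permutation commutes with an odd one, so $g(\eta)$ and $h(\eta)$ are conjugate in $\Alt(Y)$. Choosing the conjugator as a function of the pair $(g(\eta),h(\eta))$, we get a local function conjugating $g$ to $h$.
\endproof

\subsection{Proof of Theorem \ref{amen}}

Let $E_k$ be the ball of radius $k$ in $\Phi$. We construct full schemes $S_k$ over groups $Q_k$, integers $n_1<n_2<\cdots$, and finite sets $\emptyset=R_0\subseteq R_1\subseteq\cdots$, where $R_k$ holds in both $G_k=G(S_k)$ and $G_{k+1}$. Let $S_1$ be any full scheme; one exists by Lemma \ref{refine}.

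Given $S_k$, let $Q_{k+1}$ be the group provided by Lemma \ref{change} for $S_k$ and $E_k\cap\Phi_0$. Then choose $n_k$ so that $f(n)\ge|Q_{k+1}|$ for all $n\ge n_k$. Let $R_k\supseteq R_{k-1}$ be a finite set of relations of $G_k$ that contains:
\begin{enumerate}
\item[(i)] all relations of $G_k$ lying in $E_k$;
\item[(ii)] a relation $vgv\iv h\iv$ for each pair $g,h\in E_k$ conjugate in $G_k$;
\item[(iii)] defining relations of the finite subgroup $\la x_{-k},\dots,x_k\ra$;
\item[(iv)] the words $w^{|Q_k|}$ for all $w\in E_{n_k}\cap\Phi_0$.
\end{enumerate}
Obtain $S_{k+1}$ by applying Lemma \ref{change} with $R=R_k$, and then Lemma \ref{refine} with $E=E_k\setminus\Phi_0$. In $G_{k+1}$, every $g\in E_k\setminus\Phi_0$ is conjugate to $t^{\chi(g)}$. By fullness, words of $E_k\cap\Phi_0$ of equal order in $G_k$ are also conjugate in $G_{k+1}$.

Let $G=\la x,t\mid\bigcup_kR_k\ra$, and let $L$ be the image of $\Phi_0$. Then $G=L\rtimes\la t\ra$, and $L$ is locally finite by (iii). A relation of $G$ follows from some $R_k$, so it holds in $G_k$ for all large $k$. By (i), a word that is non-trivial in $G$ is non-trivial in $G_k$ for all large $k$. Hence a word from $\Phi_0$ has the same order in $G$ as in $G_k$ for all large $k$. In particular, $x\ne1$ in $G$. Now (ii) gives statement (2).

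By (2), the ball of radius $n$ meets exactly $2n$ conjugacy classes outside $L$. Let $n_k<n\le n_{k+1}$. By (iv), the orders of the elements of $L$ in this ball divide $|Q_{k+1}|$. So these elements lie in at most $|Q_{k+1}|\le f(n)$ classes. This proves (3).

The group $L$ is infinite. Otherwise some $t^n$ with $n>0$ would be central, although it is conjugate to $xt^n\ne t^n$. If $x_0\in\la x_1,\dots,x_m\ra$, then the conjugate finite groups $\la x_0,\dots,x_{m-1}\ra\le\la x_1,\dots,x_m\ra$ coincide. They are then normalized by $t$ and equal to $L$, a contradiction. Thus
\begin{equation}\label{asc}
x_0\notin\la x_1,x_2,\dots\ra .
\end{equation}
Positive words in $t$ and $xt$ have the form $x_0^{\varepsilon_0}\cdots x_{n-1}^{\varepsilon_{n-1}}t^n$ with $\varepsilon_i\in\{0,1\}$. By (\ref{asc}) these elements are pairwise distinct, which proves (1). \qed

\section{Diagram groups}

For the definition of diagram groups see \cite[Section 3]{GS}.

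\begin{con}[{\cite[Conjecture 3.3]{GS}}]\label{c2}
A finitely generated diagram group has exponential conjugacy growth if and only if it has exponential growth, and if and only if it has a non-Abelian free subsemigroup.
\end{con}

The last two conditions are shown to be equivalent in \cite{GS}. A group of exponential growth is non-Abelian, so the conjecture follows from the next theorem. We do not claim that the constant is optimal.

\begin{theorem}\label{diag}
Let $G$ be a finitely generated non-Abelian subgroup of a diagram group. Then, for every finite generating set of $G$,
$$\liminf_{n\to\infty}g_c(n)^{1/n}\ge2^{1/9}.$$
\end{theorem}

We need only the following fact about diagram groups.

\begin{theorem}[Guba and Sapir \cite{GS5}]\label{univ}
There are a right angled Artin group $A$ and an action of the R.~Thompson group $F$ on $A$, permuting the standard generators, such that $A\rtimes F$ is bi-orderable and contains every countable diagram group.
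\end{theorem}

The \emph{profile} of a finitely supported function from a totally ordered set to $\Z$ is the list of its non-zero values, read in order.

\begin{lemma}\label{profile}
Let $p_1<\dots<p_n$ be points of a totally ordered set $P$, let $|I|=3$, and let $f_k\colon P\to\Z$, $k\in I^n$, be finitely supported. Suppose that whenever $k$ and $k'$ first differ in coordinate $i$, the functions $f_k,f_{k'}$ agree below $p_i$ and differ at $p_i$. Then the $f_k$ have at least $2^n$ different profiles.
\end{lemma}

\proof
The value $f_k(p_i)$ depends only on $k_1,\dots,k_i$. For given $k_1,\dots,k_{i-1}$, it vanishes for at most one $k_i$. So at least $2^n$ tuples $k$ satisfy $f_k(p_i)\ne0$ for all $i$. If two of them first differ in coordinate $i$, their profiles share the terms coming from points below $p_i$ and differ in the next term.
\endproof

\subsection{Subgroups of $F$}

We view $F$ as a group of piecewise linear homeomorphisms of $[0,1]$, composed from right to left. For $w\in F$ and $0<s<1$ put $J_w(s)=\log_2(w'(s+)/w'(s-))\in\Z$. Then $J_{vw}(s)=J_v(w(s))+J_w(s)$. In particular, $\sum_s|J_w(s)|=O(m)$ for words $w$ of length $m$ in a fixed finite set.

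If $w(s)>s$, put
$$T_w(s)=\sum_{j\in\Z}J_w(w^j(s)).$$
This is a version of the piecewise linear Mather invariant (see \cite{BS,Mat}). Call the profiles of $T_w$ on the intervals $[s,w(s))$, where $w(s)>s$, the \emph{codes} of $w$. For $h\in F$ we have $J_{hwh\iv}(h(s))=J_h(w(s))+J_w(s)-J_h(s)$. Summing along an orbit gives $T_{hwh\iv}(h(s))=T_w(s)$. So conjugate elements have the same codes. Codes coming from one component of $\{s:w(s)>s\}$ are cyclic shifts of each other, and their length is at most the number of breakpoints in that component. Hence a word of length $m$ has $O(m)$ codes, each of length $O(m)$.

\begin{prop}\label{F}
If $x,y\in F$ do not commute, then the words of length at most $9n+O(\log n)$ in $x,y$ represent at least $2^n/n^{O(\log n)}$ conjugacy classes of $F$. The implied constants depend on $x,y$.
\end{prop}

\proof
Let $c=[x,y]$, and let $[0,p]$ be the largest initial interval fixed pointwise by $c$. The right slope of $c$ at $p$ is not $1$, so $x$ and $y$ do not both fix $p$. Thus $p>0$, $J_c(p)\ne0$, and $z(p)>p$ for some $z\in\{x^{\pm1},y^{\pm1}\}$. Let $a$ and $b$ be the limits of $z^j(p)$ as $j\to-\infty$ and $j\to+\infty$. Replacing $c$ by $c\iv$ if necessary, assume that either $c(b)<b$, or $c(b)=b$ and $c'(b-)\le1$. Then $z$ and $c$ fix $a$ and map $[p,b]$ into itself.

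For $k\in\{0,1,2\}^n$ put
$$u_k=c^{k_1}z\,c^{k_2}z\cdots c^{k_n}z,\qquad p_i=z^{i-n-1}(p).$$
The length of $u_k$ is at most $9n$. Let $v=c^{k_1}z\cdots c^{k_{i-1}}z$. On $[0,p_{i+1}]$ the map $u_k$ coincides with $vc^{k_i}z^{n-i+1}$. So $J_{u_k}-J_{vz^{n-i+1}}$ vanishes below $p_i$ and equals $k_iJ_c(p)$ at $p_i$. By Lemma \ref{profile}, the functions $J_{u_k}$ have at least $2^n$ different profiles on $[p_1,p)$.

Fix $u=u_k$. We claim that there is a positive word $r$ in $z,c$ of length $O(\log n)$ such that $u$ has no breakpoints in $r([p,b))$. If $c(b)=b$, then $z$ and $c$ are linear on some interval $(b-\varepsilon,b)$ and map it into itself. In this case take $r=z^m$ with $z^m(p)>b-\varepsilon$. If $c(b)<b$, fix $m$ with $z^m(p)>c(b)$. Then $c$ and $z^m$ map $[p,b]$ onto disjoint subintervals, and hence so do the $2^l$ positive words of length $l$ in $c$ and $z^m$. Since $u$ has $O(n)$ breakpoints, one of these words works for some $l=O(\log n)$.

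Put $w=ru$ and $q=r(p)\in[p,b)$. Since $u(p_1)=p$, we have $w(p_1)=q$. For $s\in[p_1,q)$,
\begin{equation}\label{error}
T_w(s)-J_u(s)=\sum_{j\ne0}J_u(w^j(s))+\sum_{j\in\Z}J_r(uw^j(s)).
\end{equation}
For $j>0$ the point $w^j(s)$ lies in $r([p,b))$, where $J_u=0$. For $j<0$ it lies in $(a,p_1)$, where $u=z^n$. The number of breakpoints of $z^n$ in $(a,p_1)$ is bounded independently of $n$. Indeed, each of them is $z^{i-n}(s_0)$, where $i\ge1$, $s_0>a$ is a breakpoint of $z$, and $z^i(s_0)<p$; there are finitely many such pairs $(s_0,i)$. Also, $r$ has $O(\log n)$ breakpoints. Different points of $[p_1,q)$ have disjoint $w$-orbits, so (\ref{error}) vanishes for all but $O(\log n)$ points $s$.

Thus the profile of $J_u$ on $[p_1,p)$ is obtained from a code of $w$ by inserting, deleting or changing $O(\log n)$ terms and taking a prefix. The new terms are integers of size $O(n)$. So one conjugacy class accounts for at most $n^{O(\log n)}$ of these profiles.
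\endproof

\subsection{Proof of Theorem \ref{diag}}

Let $X$ be a finite generating set of $G$. Its diagrams involve finitely many cells, so $G$ lies in a countable diagram group. By Theorem \ref{univ} we may assume that $G\le A\rtimes F$. If the image $\bar G$ of $G$ in $F$ is non-Abelian, apply Proposition \ref{F} to the images of two elements of $X$. From now on let $\bar G$ be Abelian.

Let $A_0\le A$ be generated by the standard generators fixed by $\bar G$. Killing $\bar G$ and all other standard generators defines a homomorphism $\rho\colon A\rtimes\bar G\to A_0$.

Suppose first that $\rho(G)$ is non-Abelian. Every non-Abelian subgroup of a right angled Artin group maps onto the free group $F_2$ \cite{AM}. So $G$ maps onto $F_2$, and the images of some two elements of $X$ freely generate a subgroup $K$. By M.~Hall's theorem \cite{MHall}, $K$ is a retract of a subgroup of some finite index $m$ in $F_2$. Hence a conjugacy class of $F_2$ contains at most $m$ conjugacy classes of $K$. Counting positive words gives $g_c(n)\ge2^n/(mn)$.

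Suppose now that $\rho(G)$ is Abelian. Choose $x,y\in X$ with $c=[x,y]\ne1$. Then $c\in A$ and $\rho(c)=1$. Take a variable $Y_\alpha$ for each standard generator $\alpha$ of $A$, and let two variables commute when the generators do. The Magnus map $\mu(\alpha)=1+Y_\alpha$ embeds $A$ into the group of units of the ring of formal power series in these variables over $\Z$ \cite{DK}. Write $\mu(c)=1+\lambda+\cdots$, where $\lambda\ne0$ is homogeneous of degree $d\ge1$ and the dots stand for terms of higher degree.

A bi-order of $A\rtimes F$ restricts to an $F$-invariant total order on the generators. Comparing lexicographically least spellings gives an $F$-invariant total order on the monomials of degree $d$. Let $w\in A$ satisfy $\mu(w)=1+\lambda_w+\cdots$, with $\lambda_w$ homogeneous of degree $d$. Conjugation by $A$ does not change $\lambda_w$, and conjugation by $F$ moves its monomials preserving their order. So the profile of the coefficients of $\lambda_w$ is a conjugacy invariant.

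Since $\rho(c)=1$, every monomial of $\lambda$ contains a variable moved by $\bar G$. Choose $z\in X$ whose image $\bar z\in F$ moves a variable of some monomial of $\lambda$. Then $\bar z$ moves that monomial, because an order preserving permutation of a finite set is trivial. Let $P$ be the set of all monomials of degree $d$ moved by $\bar z$, and let $p$ be the least element of $P$ occurring in $\lambda$. Inverting $z$ if necessary, assume that $\bar zp>p$. For $k\in\{-1,0,1\}^n$ put
$$w_k=zc^{k_1}zc^{k_2}\cdots zc^{k_n}z^{-n}.$$
This element has length at most $6n$, and $\lambda_{w_k}=\sum_ik_i\,\bar z^i\lambda$. The least monomial from $P$ in $\bar z^i\lambda$ is $p_i=\bar z^ip$. By Lemma \ref{profile}, the coefficients of the $\lambda_{w_k}$ have at least $2^n$ different profiles on $P$. A monomial of $\lambda_{w_k}$ outside $P$ must occur in $\lambda$. So the profile on $P$ is obtained from the whole profile, which has $O(n)$ terms, by deleting a bounded number of terms. Therefore $g_c(6n)\ge2^n/n^{O(1)}$. \qed

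\section{Groups acting on simplicial trees}

\begin{con}[{\cite[Conjecture 4.1]{GS}}]\label{c3}
A finitely generated group of exponential growth with a faithful non-trivial action on a simplicial tree has exponential conjugacy growth.
\end{con}

All our actions are without inversions. An action is \emph{minimal} if there is no proper invariant subtree. For minimal actions without a fixed end, the conjecture is known when some segment has finite pointwise stabilizer, because the group is then acylindrically hyperbolic \cite{MO,HO}. The next theorem puts no restriction on the size of stabilizers. Iozzi, Pagliantini and Sisto \cite{IPS} proved an analogous alternative for quasimorphisms, also by labeling segments with their orbits.

\begin{theorem}\label{tree}
Let a finitely generated group $G$ act minimally on a simplicial tree. Then $G$ has exponential conjugacy growth unless
\begin{enumerate}
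\item[(a)] $G$ fixes an end, or
\item[(b)] for every geodesic path $\gamma$ of positive length, all geodesic extensions $\gamma e$ of $\gamma$ by one edge lie in one $G$-orbit.
\end{enumerate}
\end{theorem}

\proof
Suppose that no end is fixed and that $\gamma e_1,\gamma e_2$ lie in different orbits. Since $G$ is finitely generated and the action is minimal, every edge lies on the axis of a hyperbolic element \cite{CM}.

For $i=1,2$ we first find $g_i\in G$ and a geodesic $\pi_i$ that begins with $\gamma e_i$ and ends with $g_i\gamma$. Let $h$ translate along an axis through $e_i$ in the direction of $e_i$, and let $\omega$ be its repelling end. Let $h'$ translate along an axis through the first edge of $\gamma$, against the direction of that edge. The orbit $G\omega$ contains an end other than the repelling end of $h'$, and a high power of $h'$ moves this end behind the first edge of $\gamma$. So some translate $f\gamma$ points away from $\omega$. For large $m$, the path $h^mf\gamma$ lies beyond $e_i$ and still points away from $\omega$. Take $g_i=h^mf$.

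Let $W_i$ be the word whose letters are the $G$-orbits of the successive subpaths of $\pi_i$ of length $|\gamma|+1$. Consider $g=g_{i_1}\cdots g_{i_n}$. Each of the paths $\pi_{i_1},\ g_{i_1}\pi_{i_2},\ g_{i_1}g_{i_2}\pi_{i_3},\dots$ overlaps the next in a translate of $\gamma$, which contains an edge. So these $n$ paths and their $\la g\ra$-translates form a geodesic line, the axis of $g$. Along one period of the axis we read $W_{i_1}\cdots W_{i_n}$. Up to a cyclic shift, this word depends only on the conjugacy class of $g$. The words $W_1,W_2$ start with different letters, so we get $2^n$ different words of length $O(n)$. Hence the elements $g$ lie in at least $2^n/O(n)$ conjugacy classes.
\endproof

\begin{cor}\label{hnn}
A finitely generated group has exponential conjugacy growth if it is an HNN extension with both associated subgroups proper, or an amalgam $A*_CB$ with $C\ne B$ and $|C\backslash A/C|\ge3$.
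\end{cor}

\proof
The action on the Bass--Serre tree has one orbit of edges, and a vertex stabilizer fixes no adjacent edge. So the action is minimal and (a) fails. For an HNN extension the tree has an invariant orientation, and an edge can be continued both with and against it. For an amalgam, the orbits of geodesics of length $2$ with middle vertex of type $A$ correspond to the double cosets $CaC\ne C$. So (b) fails too.
\endproof

The statement on HNN extensions can also be derived from Collins' conjugacy lemma. It contains \cite[Theorem 4.2]{GS}, and its hypothesis cannot be weakened to one proper subgroup. Indeed, by (\ref{asc}), the group of Theorem \ref{amen} is an ascending HNN extension of $H=\la x_0,x_1,\dots\ra$ with $tHt\iv\ne H$. So exception (a) is needed. The next theorem shows that (b) is needed too, and disproves Conjecture \ref{c3}.

\begin{theorem}\label{amal}
There is a $4$-generated torsion-free simple group $G$, containing a non-Abelian free subgroup, that acts faithfully and minimally on a simplicial tree with no fixed vertex or end, and in which two non-trivial elements are conjugate if and only if they have the same translation length. For a suitable generating set, $g_c(n)=\lfloor n/2\rfloor+2$ for all $n\ge1$.
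\end{theorem}

As in \cite{Osin}, we alternately add conjugating letters and restore finite generation. For the second step we use a variant of the Higman--Neumann--Neumann embedding \cite{HNN} while enlarging the edge group, in the spirit of Dunwoody's folding sequences \cite{Dun}.

\begin{lemma}\label{double}
Let $C\le A$, and let $a_j,a_j'\in A\setminus C$ for $j\in J$. In the free product of $A$ and the free group on letters $c_j$, put $d_j=a_j\iv c_ja_j'$. Then $C$ and all the $c_j,d_j$ generate the free product of $C$ and a free group with basis $\{c_j,d_j\}$. This subgroup meets $A$ in $C$.
\end{lemma}

\proof
Take a reduced word in $C$ and the letters $c_j,d_j$ that contains at least one such letter, and substitute $a_j\iv c_ja_j'$ for $d_j$. Cancellation could only come from two successive letters with the same index and opposite exponents, separated by some $g\in C$. If both are $c$-letters or both are $d$-letters, then $g\ne1$, and after substitution they are separated by a conjugate of $g$. Otherwise they are separated by a product of $g$ and one of $a_j^{\pm1},(a_j')^{\pm1}$, which is non-trivial. So no letter cancels, and the word does not represent an element of $A$.
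\endproof

\begin{lemma}\label{absorb}
Let $A$ be countable and torsion-free, $C\le A$, $1\ne a\in A$ and $\la a\ra\cap C=1$. Then $A$ embeds into a torsion-free group $A^*$ with free subgroups $K,K'$ of rank $2$ such that
$$A^*=\la a,K\ra,\qquad\la C,K,K'\ra=C*K*K',\qquad(C*K*K')\cap A=C.$$
\end{lemma}

\proof
Let $K'$ be free on $k',l'$. List the elements $ak'$, $al'$ and $ak'gl'$ $(g\in A)$ of $A*K'$ as $h_1,h_2,\dots$. Together with $a$ they generate $A*K'$. No non-zero power of $a$ or of an $h_i$ lies in $C*K'$. So in $P=A*K'*\la k\ra$ each of the families $\{k^iak^{-i}\}_{i\ge1}$ and $\{k^ih_ik^{-i}\}_{i\ge1}$ freely generates a subgroup meeting $M=C*K'*\la k\ra$ trivially. Form the HNN extension
$$A^*=\la P,\,l\mid l\,k^iak^{-i}\,l\iv=k^ih_ik^{-i},\ i\ge1\ra.$$
It is torsion-free and is generated by $a,k,l$. By Britton's lemma, $\la M,l\ra=M*\la l\ra$, and this subgroup meets $P$ in $M$. Take $K=\la k,l\ra$.
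\endproof

\begin{proof}[Proof of Theorem \ref{amal}]
A \emph{stage} $(A,B,C,K,a,b)$ consists of countable torsion-free groups $A,B$ with a common subgroup $C$, a free subgroup $K\le B$ of rank $2$ with $\la C,K\ra=C*K$, and non-trivial elements $a\in A$, $b\in B$ with $\la a\ra\cap C=1$ and $\la b\ra\cap(C*K)=1$. Start with $A=\la a\ra$, $B=\la b\ra*K$, $C=1$.

Given a stage, consider all pairs of sequences
\begin{equation}\label{pairs}
(a_1,b_1,\dots,a_n,b_n),\qquad(a_1',b_1',\dots,a_n',b_n')
\end{equation}
with $n\ge1$, $a_i,a_i'\in A\setminus C$ and $b_i,b_i'\in B\setminus(C*K)$. For each pair take new letters $c_i,d_i$, with $i$ modulo $n$. Let $A_1$ be the free product of $A$ and the free group on all $c$-letters. Let $B_1$ be the free product of $B$ and the free group on all $d$-letters. Set
\begin{equation}\label{ladder}
d_i=a_i\iv c_ia_i'\ \text{ in }A_1,\qquad c_{i+1}=b_i\iv d_ib_i'\ \text{ in }B_1.
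\end{equation}
Let $C_1$ be the free product of $C$ and the free group on all new letters. By Lemma \ref{double}, applied to $C\le A$ and to $C*K\le B$, these formulas embed $C_1$ into $A_1$ and $C_1*K$ into $B_1$. Moreover, $C_1\cap A=C$ and $(C_1*K)\cap B=C*K$.

Embed $A_1$ into a countable torsion-free group $A_2$ in which all non-trivial elements are conjugate \cite{HNN}. Apply Lemma \ref{absorb} to $A_2,C_1,a$, and identify the resulting subgroup $K\le A^*$ with $K\le B_1$. Then
$$(B_1,\ A^*,\ C_1*K,\ K',\ b,\ a)$$
is again a stage, with the two sides interchanged.

Iterate this step. Let $\hat A$ and $\hat B$ be the unions of the chains of groups containing $a$ and $b$ respectively. Let $\hat C$ be the union of the common subgroups, and put $G=\hat A*_{\hat C}\hat B$. This group is torsion-free. Since $\la a\ra\cap\hat C=\la b\ra\cap\hat C=1$, the elements $a,b$ freely generate a free subgroup, and the action on the Bass--Serre tree is minimal and fixes no vertex or end.

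Let $X$ consist of $a$, $b$ and a basis of the initial $K$. The subgroup $\la X\ra$ contains $A^*=\la a,K\ra$. So it contains $K'$, hence the group $\la b,K'\ra$ produced at the second step, and so on. Thus $X$ generates $G$.

All non-trivial elements of $\hat A$ are conjugate, and so are those of $\hat B$. Since $\hat C\ne1$, the non-trivial elliptic elements of $G$ form one class. Every hyperbolic element has some translation length $2n$ and is conjugate to a product $g=a_1b_1\cdots a_nb_n$ with $a_i\in\hat A\setminus\hat C$, $b_i\in\hat B\setminus\hat C$. At every stage $C*K\le\hat C$. So two such products $g,g'$ of the same length occur as a pair (\ref{pairs}) at some step. By (\ref{ladder}), $a_id_i=c_ia_i'$ and $b_ic_{i+1}=d_ib_i'$ in $G$, whence $gc_1=c_1g'$. This proves the description of the conjugacy classes.

A word of length $n$ in $X$ has translation length at most $n$, and $(ab)^m$ has translation length $2m$. Therefore $g_c(n)=\lfloor n/2\rfloor+2$. Finally, a non-trivial normal subgroup contains either $a$, or both $(ab)^m$ and $a(ab)^m$ for some $m\ge1$. In either case it contains $a$, hence all elliptic elements, and so equals $G$. Thus $G$ is simple, and its action is faithful.
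\end{proof}

\end{document}
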